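\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\begin{center}
{\Large \bf Two-Dimensional Dominated Bundles\\[2pt]
and Shub's Entropy Conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\footnotetext{AMS classification: 37B40, 37C05, 37D30}

\begin{abstract}
Let $f$ be a $C^1$ diffeomorphism of a closed manifold $M$ with a
dominated splitting $TM=E\oplus F$, $p=\dim F\geq2$. Suppose that every
point lies on a complete immersed $p$-manifold uniformly transverse to
$E$. We prove that the spectral radius of $f$ on $H_{p-1}(M;\R)$ satisfies
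$$\log\spr_{p-1}(f)\leq\max\{\htop(f),\,v_{p-2}(f)\},$$
where $v_{p-2}(f)$ is the mean growth rate of $(p-2)$-dimensional volume.
As a consequence, Shub's entropy conjecture holds for dominated splittings
into any number of bundles of dimension at most two, under a one-sided
weak integrability condition. No invariant foliation and no uniformly
hyperbolic direction is needed. The condition is invariant under
deformation. In particular, the conjecture holds on every connected
component of the space of partially hyperbolic diffeomorphisms with
two-dimensional center that contains a dynamically coherent one.
\end{abstract}

\section{Introduction}

How much topological entropy is forced by the action of a map on homology
is a basic question of smooth dynamics. In 1974 Shub \cite{Sh} conjectured
that the entropy of a $C^1$ map is at least the logarithm of the spectral
radius of this action. In 1975 Manning \cite{Man} proved the inequality
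for the first homology group, and Shub and Williams \cite{SW} and Ruelle
and Sullivan \cite{RS} treated Axiom A diffeomorphisms without cycles. In
1987 Yomdin \cite{Yo} proved the conjecture for $C^\infty$ maps. In class
$C^1$ it is known for partially hyperbolic diffeomorphisms with
one-dimensional center (Saghin and Xia \cite{SX}), for centers that split
into dominated lines \cite{DFPV}, away from homoclinic tangencies (Liao,
Viana and Yang \cite{LVY}), and for dominated splittings without mixed
behavior (Yang and Cao \cite{YC}). It is also known on infra-nilmanifolds
\cite{MP}. A non-invertible $C^1$ counterexample was announced in 2026
\cite{OAI}; the case of diffeomorphisms is recorded as open in \cite{WW}.
\smallskip

The $C^1$ results on dominated splittings rest on one of two facts: volume
growth is bounded by the entropy, or the dynamics creates no entropy at
small scales. Neither is available once a two-dimensional bundle carries
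exponents of both signs. Such a bundle allows homoclinic tangencies and
arbitrarily small horseshoes \cite{DF}, and already on a surface the length
of an iterated curve can grow faster than the entropy allows \cite{Yo}. The
purpose of this paper is to handle such bundles. Each of them contributes
one degree of homology that volume estimates miss. We observe that a cycle
of this degree can be cut into hypersurfaces inside manifolds almost
tangent to a dominating bundle. In codimension one, Manning's device of
shortening chains of Bowen balls controls how the iterated hypersurfaces
cancel. The pieces have boundaries, but these have one dimension less, and
their volume is controlled by the next dominated splitting. We use
Manning's device over time blocks of fixed length, so that the boundaries
enter only as the inhomogeneous term of a linear recursion.
\smallskip

The argument requires complete manifolds transverse to one side of the
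splitting, but they need not be invariant, disjoint or tangent to a
bundle. Their existence persists under arbitrary deformations that keep the
splitting, and for a volume-preserving diffeomorphism a single one is
enough. We therefore obtain the entropy conjecture on entire connected
components of diffeomorphisms, including components with robust homoclinic
tangencies.

\section{Results}

Let $M$ be a closed connected Riemannian manifold of dimension $d$, and let
$f$ be a $C^1$ diffeomorphism of $M$. Write $m(A)=\|A^{-1}\|^{-1}$ for an
invertible linear map $A$.

\begin{Def}\label{def:main}
(1). (Dominated splitting) A continuous $Df$-invariant splitting
$TM=E_1\oplus\cdots\oplus E_\ell$ is dominated if there is $N\geq1$ such
that
$$\|Df^N|_{E_i(x)}\|\leq\tfrac12\,m(Df^N|_{E_j(x)})
\quad\text{for all }x\in M\text{ and }i<j.$$
In a splitting $E\oplus F$ we allow one of the bundles to be zero.

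(2). (Sheets) Let $TM=E\oplus F$ be dominated. An $F$-sheet is a $C^1$
immersion $\iota:W\to M$ of a connected manifold without boundary, of
dimension $\dim F$, such that the induced metric on $W$ is complete and the
angle between $D\iota(TW)$ and $E$ is bounded away from zero. We say that
$F$ is swept by sheets if every point of $M$ lies on an $F$-sheet.
Exchanging $E$ and $F$ gives the same notions for $E$.
\end{Def}

A bundle is swept by sheets if it is weakly integrable in the sense of
\cite{BBI}, that is, if every point lies on a complete immersed manifold
tangent to it. It is also swept by sheets if some foliation with $C^1$
leaves and continuous tangent bundle is transverse and complementary to the
other bundle.

Let $\spr_k(f)$ be the spectral radius of $f_*$ on $H_k(M;\R)$, let
$\spr(f)=\max_k\spr_k(f)$, and put
$$v_k(f)=\limsup_{n\to\infty}\frac1n\log\int_M\|\wedge^kD_xf^n\|\,dx.$$
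The entropy conjecture is the inequality $\log\spr(f)\leq\htop(f)$. Our main
estimate is the following.

\begin{Thm}\label{thm:1}
Let $TM=E\oplus F$ be a dominated splitting for a $C^1$ diffeomorphism $f$,
with $p=\dim F\geq2$. If $F$ is swept by sheets, then
$$\log\spr_{p-1}(f)\leq\max\{\htop(f),\,v_{p-2}(f)\}.$$
In particular, if $f$ also has a dominated splitting $E'\oplus F'$ with
$\dim F'=p-2$, then $\log\spr_{p-1}(f)\leq\htop(f)$.
\end{Thm}

{\bf Remark.} The second assertion follows from the first, because
$v_{\dim F'}(f)\leq\htop(f)$ (Lemma \ref{lem:vol}). The point of the theorem
is that $v_{p-1}(f)$ does not appear in it.
\bigskip

Applying Theorem \ref{thm:1} to $f$ or to $f^{-1}$, once for each
two-dimensional bundle, gives the entropy conjecture.

\begin{Thm}\label{thm:2}
Let $TM=E_1\oplus\cdots\oplus E_\ell$ be a dominated splitting for a $C^1$
diffeomorphism $f$. Suppose that each $E_i$ satisfies one of the following
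conditions:
\begin{itemize}
\item[(a)] $\dim E_i=1$;
\item[(b)] the Lyapunov exponents along $E_i$ are non-negative for all
invariant measures, or are non-positive for all invariant measures;
\item[(c)] $\dim E_i=2$, and at least one of the bundles
$E_1\oplus\cdots\oplus E_i$ and $E_i\oplus\cdots\oplus E_\ell$ is swept by
sheets.
\end{itemize}
Then $\log\spr(f)\leq\htop(f)$.

Moreover, the property of being swept by sheets in (c) is constant on each
connected component of the space of $C^1$ diffeomorphisms having a
dominated splitting with the given dimensions. If every point of $M$ is
chain recurrent, this property holds as soon as one sheet exists.
\end{Thm}

Recall that $f$ is partially hyperbolic if it has a dominated splitting
$E^s\oplus E^c\oplus E^u$ with $E^s$ uniformly contracted and $E^u$
uniformly expanded. It is dynamically coherent if $E^{cs}=E^s\oplus E^c$
and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations. The bundles
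$E^s$ and $E^u$ satisfy (b), so we obtain two corollaries.

\begin{Cor}\label{cor:1}
Let $\mathcal U$ be a connected component of the space of $C^1$ partially
hyperbolic diffeomorphisms of $M$ with $\dim E^c=2$ and given $\dim E^u$.
Suppose that some element of $\mathcal U$ is dynamically coherent or, more
generally, has one of the bundles $E^{cs}$, $E^{cu}$ weakly integrable. Then
every $f\in\mathcal U$ satisfies the entropy conjecture.
\end{Cor}

\begin{Cor}\label{cor:2}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism with $\dim E^c=2$
that is transitive or preserves a volume. If there is one $E^{cu}$-sheet or
one $E^{cs}$-sheet, then $f$ satisfies the entropy conjecture.
\end{Cor}

{\bf Remark.} Corollary \ref{cor:1} applies, for instance, to every
partially hyperbolic deformation, however large, of the product of an
arbitrary surface diffeomorphism with a sufficiently strong Anosov
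diffeomorphism. In Theorem \ref{thm:2} the sheet condition is automatic for
$i=1$ and $i=\ell$, since $M$ itself is then a sheet. We do not know whether
it can be removed for the other bundles. Thus the case of a two-dimensional
center for which neither $E^{cs}$ nor $E^{cu}$ is swept by sheets is not
settled here.

\section{Proof of Theorem \ref{thm:1}}

The proof estimates the pairing in cohomology one sheet at a time. We begin
with two reductions. Replacing $f$ by $f^N$ multiplies $\htop$,
$\log\spr_k$ and $v_k$ by $N$, so we take $N=1$ in Definition
\ref{def:main}. We also assume that $M$ is oriented. Indeed, $f$ and its
splitting lift to the orientation cover, and so do sheets after passing to
their universal covers. The lift has the same $\htop$ and $v_k$, and the
real cohomology of $M$ injects equivariantly into that of the cover.

Write $h=\htop(f)$. By Poincar\'e duality, $\log\spr_k(f)\leq\lambda$
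provided that, for some $m\geq1$ and all smooth closed forms $\eta$ and
$\omega$ of degrees $k$ and $d-k$,
\begin{equation}\label{eq:dual}
\limsup_{n\to\infty,\ m\mid n}\ \frac1n\log
\Big|\int_M\omega\wedge(f^n)^*\eta\Big|\leq\lambda .
\end{equation}
The integral computes the cohomological pairing also for $C^1$ maps, as one
sees by smooth approximation. In particular,
\begin{equation}\label{eq:spv}
\log\spr_k(f)\leq v_k(f)\quad\text{for all }k.
\end{equation}
For $\tau>0$ let $\cC_\tau$ be the field of cones
$\{v^E+v^F:\|v^E\|\leq\tau\|v^F\|\}$. Domination gives
$Df(\cC_\tau)\subset\cC_{\tau/2}$.

The first lemma is known; see Yang and Zang \cite{YZ}. It comes from the
fact that a disc tangent to the cones stays a graph while it follows a Bowen
ball, as in Sun and Tian \cite[Lemma 3.4]{ST}, who adapted an argument of
Ma\~n\'e \cite{Ma}. We include a short proof.

\begin{Lem}\label{lem:vol}
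If $TM=E\oplus F$ is dominated and $p=\dim F$, then $v_p(f)\leq h$.
\end{Lem}

{\bf Proof} We may assume $p\geq1$. Embed $M$ in a Euclidean space. For
$y\in M$ let $\pi_y^E$ and $\pi_y^F$ be the orthogonal projection to $T_yM$
followed by the projections of the splitting. Say that $z$ is related to $y$
if $\|\pi^E_y(z-y)\|\leq\|\pi^F_y(z-y)\|$. Uniformly in $y$,
$$\pi^{E}_{f(y)}(f(z)-f(y))=D_yf\,\pi^E_y(z-y)+o(|z-y|),$$
and the same holds for $F$. Hence there are $\delta,c>0$ with the following
properties. If $z$ is related to $y$ and $d(y,z)\leq2\delta$, then $f(z)$ is
related to $f(y)$. If $z$ is related to $y$ and both lie within $\delta$ of
$x$, then $\|\pi_x^F(z-y)\|\geq c|z-y|$. If $d(x,y)\leq\delta$, then
$\pi^F_x$ has Jacobian at least $c$ on every $p$-plane in $\cC_1(y)$.

Cover $M$ by finitely many small boxes, each smoothly foliated by $p$-discs
that are tangent to $\cC_{1/2}$ and in which any two points are related. Let
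$D$ be one of these discs, and consider a Bowen ball
$$B=\{y:\ d(f^j(x),f^j(y))\leq\delta,\ 0\leq j\leq n\}.$$
The map $\pi^F_{f^n(x)}$ is injective on $f^n(D\cap B)$, with Jacobian at
least $c$. So $f^n(D\cap B)$ has uniformly bounded volume. Therefore
$\vol f^n(D)\leq Cr_n$, where $r_n$ is the least number of such Bowen balls
covering $M$.

In a continuous metric making $E$ and $F$ orthogonal, the $p$ largest
singular values of $Df^n$ are those along $F$. Also, the projection to $F$
along $E$ commutes with $Df^n$. Thus
$$\|\wedge^pDf^n\|\leq C|\det Df^n|_F|\leq C'|\det Df^n|_{TD}|.$$
By Fubini's theorem $\int_M\|\wedge^pDf^n\|\leq C''r_n$, and the lemma
follows. \hfill$\Box$
\bigskip

Let $A_\tau$ be the set of points lying on an $F$-sheet tangent to
$\cC_\tau$. The image of a sheet under $f$ is a sheet. Two sufficiently
close points are mapped one to the other by a diffeomorphism so $C^1$-close
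to the identity that it carries $\cC_\tau$ into $\cC_{2\tau}$. Hence for
each $\tau$ there is $\rho_\tau>0$ such that
\begin{equation}\label{eq:trap}
f(A_\tau)\subset A_{\tau/2},\qquad
\{y:\ d(y,A_\tau)<\rho_\tau\}\subset A_{2\tau}.
\end{equation}

\begin{Lem}\label{lem:narrow}
If $F$ is swept by sheets, then $A_\tau=M$ for every $\tau>0$.
\end{Lem}

{\bf Proof} By \eqref{eq:trap}, the interiors of the sets $A_\tau$ form an
increasing cover of $M$. So $A_\tau=M$ for some $\tau$, and then
$M=f^n(M)\subset A_{\tau/2^n}$ for all $n$. \hfill$\Box$
\bigskip

The next lemma cuts a cycle of dimension $p-1$ into pieces carried by
sheets.

\begin{Lem}\label{lem:cut}
Suppose that $F$ is swept by sheets. Every smooth $(d-p+1)$-form on $M$ is a
finite sum of forms
$$\theta\wedge dw,\qquad dw=dw_1\wedge\cdots\wedge dw_{d-p},$$
of the following kind: $(u,w)\in\R^p\times\R^{d-p}$ are smooth coordinates
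on a box, $\theta$ is a smooth $1$-form with compact support in the box, and
each disc $D_w=\{w=\mathrm{const}\}$ of the box is an open piece of an
$F$-sheet tangent to $\cC_1$.
\end{Lem}

{\bf Proof} Using a partition of unity, it suffices to treat forms supported
in a small neighborhood of a given point $z$. Fix a chart centered at $z$.
Choose $\delta>0$ so small that, near $z$, every $p$-plane whose Euclidean
angle with $F(z)$ is at most $8\delta$ lies in $\cC_1$.

Consider the orthonormal linear coordinates $(u,w)$ in the chart for which
the plane $\{w=0\}$ makes an angle less than $\delta/2$ with $F(z)$. The
corresponding forms $dw$ span $\wedge^{d-p}(\R^d)^*$. Indeed, a linear
functional vanishing on an open set of decomposable forms vanishes on all of
them, being polynomial in the factors. Choose finitely many such coordinate
systems whose forms $dw^{(i)}$ span. Every $(d-p+1)$-form near $z$ can then
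be written as $\sum_i\theta_i\wedge dw^{(i)}$, with no increase of support.

Fix one of these systems. By Lemma \ref{lem:narrow}, there is a sheet
through $z$, tangent to $\cC_1$, an open piece of which is a graph
$w=\sigma(u)$, $|u|<2a$, with $\sigma(0)=0$ and $\|D\sigma\|\leq\delta$. Here
$a>0$ can be taken as small as we wish. Let $\zeta$ be a cutoff function
with values in $[0,1]$ and compact support in $\{|u|<2a\}$, equal to $1$ on
$\{|u|\leq a\}$, with $\|D\zeta\|\leq2/a$. For $|w_0|<\delta a$, replace
$\sigma$ on this piece by $\sigma+\zeta\cdot(w_0-\sigma)$. The new function
has derivative of norm at most $7\delta$. So the modified immersion is a
sheet tangent to $\cC_1$, and it contains $\{|u|<a,\ w=w_0\}$. The box
$\{|u|<a,\ |w|<\delta a\}$ is therefore as required. Take the neighborhood
of $z$ inside all these boxes. \hfill$\Box$
\bigskip

We now work on one sheet $\iota:W\to M$ tangent to $\cC_1$. Passing to its
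universal cover, we assume that $W$ is oriented. For $j\geq0$ let $g_j$ be
the metric on $W$ induced by $f^j\circ\iota$. Denote the associated
distance, open balls, norms and volume by $d_j$, $B_j(x,t)$, $|\cdot|_j$ and
$\vol_j$. With $L=\max\{\sup\|Df\|,\sup\|Df^{-1}\|\}\geq1$ we have
$$L^{-1}d_j\leq d_{j+1}\leq Ld_j .$$
Let $\theta$ be a compactly supported continuous $1$-form on $W$ whose weak
exterior derivative $d\theta$ is continuous. Put
$$Z_j=\int_W|d\theta|_j\,d\vol_j .$$
From now on $C$ denotes constants that depend only on $M$, $f$ and the
splitting. Constants denoted by $C_m$ may also depend on an integer $m$.
Neither kind depends on the sheet, on $\theta$ or on $j$.

\begin{Lem}\label{lem:local}
There are $K\geq1$ and $\rho>0$, independent of the sheet, such that the
following hold for all $j\geq0$ and $x\in W$.
\begin{itemize}
\item[(i)] If $d_j(x,y)<\rho/K$, then
$d_j(x,y)\leq K\,d(f^j\iota(x),f^j\iota(y))$.
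\item[(ii)] For $0<t\leq\rho/K$ we have
$C^{-1}t^p\leq\vol_jB_j(x,t)\leq Ct^p$. For all $t,T>0$, the cardinality of a
$t$-separated subset of $B_j(x,T)$ is bounded in terms of $t$ and $T$ only.
\item[(iii)] If $t\leq\rho/K$ and $\psi\in W^{1,1}(B_j(x,K^2t))$, there is
$c\in\R$ with
$$\int_{B_j(x,t)}|\psi-c|\leq C\int_{B_j(x,K^2t)}|d\psi|_j .$$
\item[(iv)] If $t\leq\rho/K$, there is $\psi\in W^{1,1}(B_j(x,t))$ with
$$\int_{B_j(x,t)}|\theta-d\psi|_j\leq C\int_{B_j(x,K^2t)}|d\theta|_j,\qquad
\int_{B_j(x,t)}|\psi|\leq C\int_{B_j(x,K^2t)}|\theta|_j .$$
\end{itemize}
All integrals are taken with respect to $\vol_j$.
\end{Lem}

{\bf Proof} The immersion $f^j\circ\iota$ is a sheet tangent to $\cC_1$.
Compose it with the projection to $F$ along $E$ in the exponential chart at
$f^j\iota(x)$. As long as the image stays in a neighborhood of uniform size,
the composition is a local diffeomorphism whose derivative and inverse
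derivative are uniformly bounded. By completeness, the radii of a ball of
uniform radius $\rho$ can be lifted starting from $x$. This gives a
$K$-bi-Lipschitz $C^1$ chart $\varphi:U\to B(0,\rho)\subset\R^p$ with
$\varphi(x)=0$ and $U\supset B_j(x,\rho/K)$.

Since $\varphi$ factors through $f^j\circ\iota$, we get (i) after increasing
$K$. We also get (ii) for small balls. As $d_j$ is a length metric, the
bound on separated sets extends to balls of any radius by induction on the
radius.

The set $\varphi^{-1}B(0,Kt)$ lies between $B_j(x,t)$ and $B_j(x,K^2t)$. So
(iii) is the $L^1$ Poincar\'e inequality on a Euclidean ball. For (iv) we
use the homotopy operator $T$ of Iwaniec and Lutoborski
\cite[Section 4]{IL}. On a Euclidean ball it satisfies
$$\beta=d(T\beta)+T(d\beta),\qquad
|T\beta(x)|\leq C\int|\beta(y)|\,|x-y|^{1-p}\,dy$$
for forms $\beta$ of positive degree. The second inequality shows that $T$
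is bounded on $L^1$. Take $\psi=T\theta$ in the chart $\varphi$.
\hfill$\Box$
\bigskip

Fix $r>0$ such that $R=20K^2Lr$ satisfies $R\leq\rho/K$. For each $j$ and
$x$, let $\psi_{j,x}$ be a function on $B_j(x,R)$ given by Lemma
\ref{lem:local}(iv). It is zero if $\theta$ vanishes on $B_j(x,K^2R)$. Any
function $\psi_{j,x}+\mathrm{const}$ will be called a \emph{primitive at}
$(j,x)$. Put
$$R_1=2K^2LR,\qquad z_j(x)=\int_{B_j(x,R_1)}|d\theta|_j\,d\vol_j .$$

Nearby primitives almost differ by a constant. More precisely, let $\psi$ be
a primitive at $(j,x)$ and $\tilde\psi$ a primitive at $(j',x')$, where
$|j-j'|\leq1$ and $d_j(x,x')\leq10r$. Both are defined on $B_j(x,10K^2r)$,
and
$$d(\psi-\tilde\psi)=(\theta-d\tilde\psi)-(\theta-d\psi).$$
By parts (iii) and (iv) of Lemma \ref{lem:local},
\begin{equation}\label{eq:compare}
\int_{B_j(x,10r)}|\psi-\tilde\psi-c|\,d\vol_j\leq Cz_j(x),
\end{equation}
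where $c$ is the mean of $\psi-\tilde\psi$ over $B_j(x,10r)$.

\begin{Def}\label{def:cost}
For each $j$ fix a maximal $r$-separated subset $V_j$ of $(W,d_j)$. For
$a,b\in V_j$ write $a\sim b$ if $d_j(a,b)\leq4r$. A system at time $j$ is a
family $(\psi_a)_{a\in V_j}$ such that $\psi_a$ is a primitive at $(j,a)$
and $\psi_a=0$ for all but finitely many $a$. For $a\sim b$, let
$\kappa_{ab}$ be the mean of $\psi_a-\psi_b$ over $B_j(a,10r)$. The cost of
the system is $\sum_{a\sim b}|\kappa_{ab}|$. We denote by $X_j$ the infimum
of the costs of all systems at time $j$.
\end{Def}

If $\theta$ is thought of as a hypersurface in $W$, then $Z_j$ is the volume
of its boundary at time $j$. The number $X_j$ measures the volume of the
hypersurface that is left after all cancellations at scale $r$.

\begin{Lem}\label{lem:pair}
We have $X_0\leq C\int_W|\theta|_0\,d\vol_0$. For every smooth closed
$(p-1)$-form $\eta$ on $M$ and every $n\geq0$,
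$$\Big|\int_W\theta\wedge(f^n\iota)^*\eta\Big|
\leq C\|\eta\|_\infty\,(X_n+Z_n).$$
\end{Lem}

{\bf Proof} For the first inequality take $\psi_a=\psi_{0,a}$ and use parts
(ii) and (iv) of Lemma \ref{lem:local}.

For the second, let $(\psi_a)$ be a system at time $n$. The form
$\xi=(f^n\iota)^*\eta$ is continuous and weakly closed, and
$|\xi|_n\leq C\|\eta\|_\infty$. Normalizing the functions
$\max\{0,2r-d_n(a,\cdot)\}$ gives a Lipschitz partition of unity
$(\chi_a)_{a\in V_n}$ with $|d\chi_a|_n\leq C$. Since
$\int d(\chi_a\psi_a)\wedge\xi=0$, we have
$$\int_W\theta\wedge\xi=\sum_a\int\chi_a(\theta-d\psi_a)\wedge\xi
-\int\sum_a\psi_a\,d\chi_a\wedge\xi .$$
The first sum is at most $C\|\eta\|_\infty\sum_az_n(a)$ in absolute value.
Since $\sum_b\chi_b=1$ and $\sum_ad\chi_a=0$,
$$\sum_a\psi_a\,d\chi_a=\sum_{a\sim b}(\psi_a-\psi_b)\,\chi_b\,d\chi_a .$$
By \eqref{eq:compare}, the term indexed by $(a,b)$ has $L^1$ norm at most
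$C(|\kappa_{ab}|+z_n(a))$. By Lemma \ref{lem:local}(ii), each $a$ has
boundedly many neighbors and $\sum_az_n(a)\leq CZ_n$. Now take the infimum
over all systems. \hfill$\Box$
\bigskip

We can now prove the main estimate.
\smallskip

{\bf Proof of Theorem \ref{thm:1}} Let $N_m$ be the largest cardinality of a
subset of $M$ that is $(r/K)$-separated for the distance
$\max_{0\leq i\leq m}d(f^i(x),f^i(y))$. Then
$\limsup_m\frac1m\log N_m\leq h$. The theorem will follow from a recursion
for the costs.
\smallskip

{\bf Claim.} There is a constant $C_*$, independent of $m$, such that for
all $m\geq1$ and $j\geq0$,
$$X_{j+m}\leq C_*N_m\,X_j+C_m\,Z_j .$$

Assume the claim. Fix $\varepsilon>0$ and choose $m$ with
$C_*N_m\leq e^{m(h+\varepsilon)}$. Iterating the claim and using Lemma
\ref{lem:pair}, we get for every multiple $n$ of $m$
\begin{equation}\label{eq:sheet}
\Big|\int_W\theta\wedge(f^n\iota)^*\eta\Big|\leq C_m\|\eta\|_\infty
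\Big(e^{n(h+\varepsilon)}\!\int_W|\theta|_0\,d\vol_0
+\sum_{j=0}^ne^{(n-j)(h+\varepsilon)}Z_j\Big).
\end{equation}

Let $\eta$ and $\omega$ be smooth closed forms on $M$ of degrees $p-1$ and
$d-p+1$. Decompose $\omega$ by Lemma \ref{lem:cut}, and consider one term
$\theta\wedge dw$. By Fubini's theorem,
$$\int_M\theta\wedge dw\wedge(f^n)^*\eta
=\pm\int\Big(\int_{D_w}\theta\wedge(f^n)^*\eta\Big)\,dw .$$
For each $w$, regard $D_w$ as a disc in an oriented sheet tangent to
$\cC_1$, and extend $\theta|_{D_w}$ by zero to the rest of that sheet. On
$D_w$, write $d\theta$ as the contraction of the volume form of $g_0$ with a
field $Y$ of $(p-2)$-vectors. Then $|Y|_0$ is bounded uniformly in $w$, and
$$|d\theta|_j\,d\vol_j=|Y|_j\,d\vol_0
\leq|Y|_0\,\|\wedge^{p-2}Df^j\|\,d\vol_0 .$$
The constant in \eqref{eq:sheet} does not depend on the sheet, so we can
integrate the resulting bound over $w$. For multiples $n$ of $m$ this gives
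$$\Big|\int_M\omega\wedge(f^n)^*\eta\Big|\leq
A\sum_{j=0}^ne^{(n-j)(h+\varepsilon)}\int_M\|\wedge^{p-2}D_xf^j\|\,dx,$$
where $A$ does not depend on $n$. By \eqref{eq:dual},
$\log\spr_{p-1}(f)\leq\max\{h+\varepsilon,v_{p-2}(f)\}$. Letting
$\varepsilon\to0$ gives the first assertion of the theorem. The second then
follows from Lemma \ref{lem:vol}.
\smallskip

We turn to the proof of the claim. Replacing $\iota$ by $f^j\circ\iota$, we
may assume $j=0$. Given a system $(\psi_\alpha)_{\alpha\in V_0}$ at time
$0$, with coefficients $\kappa_{\alpha\beta}$, we shall construct a system at
time $m$ and estimate its cost.
\smallskip

\emph{Step 1: Bowen balls in the sheet.} Put $D=\max_{0\leq i\leq m}d_i$, and
let $S\subset W$ be a maximal $r$-separated set for $D$. We show that
\begin{equation}\label{eq:count}
\#\big(S\cap B_0(x,3r)\big)\leq CN_m\quad\text{for every }x\in W .
\end{equation}
Cover $B_0(x,3r)$ by at most $C$ sets of $d_0$-diameter less than $r$. Let
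$s\neq s'$ be points of $S$ in one of these sets, and let $i$ be the first
time with $d_i(s,s')\geq r$. Then $1\leq i\leq m$ and
$d_i(s,s')<Lr\leq\rho/K$. By Lemma \ref{lem:local}(i),
$d(f^i\iota(s),f^i\iota(s'))\geq r/K$. So each of the sets contains at most
$N_m$ points of $S$, which proves \eqref{eq:count}.
\smallskip

\emph{Step 2: the new system.} For $y\in W$, let $\langle\psi\rangle_y$ be
the mean of a function $\psi$ over $B_0(y,rL^{-m})$ with respect to
$\vol_0$. For $0\leq i\leq m$, this ball lies in $B_i(y,r)$, its volume is at
least $C_m^{-1}$, and $\vol_0\leq C_m\vol_i$. Hence, in the situation of
\eqref{eq:compare} with $j=i\in\{0,\dots,m\}$,
\begin{equation}\label{eq:mean}
|\langle\psi-\tilde\psi\rangle_y-c|\leq C_mz_i(x)
\quad\text{for every }y\in B_i(x,9r).
\end{equation}

For each $y\in W$ choose $\alpha(y)\in V_0$ with $d_0(y,\alpha(y))<r$. For
$a\in V_m$, let $\psi'_a$ be the primitive at $(m,a)$ normalized by
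\begin{equation}\label{eq:norm}
\langle\psi'_a\rangle_a=\langle\psi_{\alpha(a)}\rangle_a .
\end{equation}
Outside a finite set of points $a$, both $\psi_{m,a}$ and $\psi_{\alpha(a)}$
vanish, and so does $\psi'_a$. Thus $(\psi'_a)$ is a system at time $m$.
Denote its coefficients by $\kappa'_{ab}$.
\smallskip

\emph{Step 3: expressing $\kappa'$ through $\kappa$.} For $a\in V_m$ put
$$e(a)=\int_{B_0(a,\,L^m(R_1+7r))}|d\theta|_0\,d\vol_0 .$$
Since $V_m$ is $rL^{-m}$-separated for $d_0$, Lemma \ref{lem:local}(ii)
gives
\begin{equation}\label{eq:err}
\sum_{a\in V_m}e(a)\leq C_mZ_0 .
\end{equation}
Fix $a\sim b$ in $V_m$, and write $P\approx Q$ if $|P-Q|\leq C_me(a)$. If
$d_m(x,a)<6r$, then $z_i(x)\approx0$ for $0\leq i\leq m$, and
$z_0(\alpha(x))\approx0$.

Join $a$ to $b$ by a path of $g_m$-length less than $5r$. The open $D$-balls
of radius $r$ centered at the points of $S$ cover this path. Among those
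that meet it, take a shortest chain of successively intersecting balls
leading from $a$ to $b$. Its centers $y_1,\dots,y_k$, $k\geq1$, are
\emph{distinct} points of $S$. With $y_0=a$ and $y_{k+1}=b$ we have
$$D(y_l,y_{l+1})<2r,\qquad d_m(y_l,a)<6r .$$
Moreover $k\leq C_m$, because $S$ is $rL^{-m}$-separated for $d_m$. Put
$\alpha_l=\alpha(y_l)$. Then $\alpha_l\sim\alpha_{l+1}$ in $V_0$.

Fix $l\in\{0,\dots,k\}$ and write $x=y_l$, $y=y_{l+1}$ and
$\Delta\psi=\langle\psi\rangle_y-\langle\psi\rangle_x$. The point $y$ lies in
$B_i(x,2r)$ for \emph{every} $i\in\{0,\dots,m\}$. We can therefore apply
\eqref{eq:mean} at $x$ and at $y$ to each pair of consecutive terms in
$$\Delta\psi'_a\approx\Delta\psi_{m,x}\approx\Delta\psi_{m-1,x}\approx\cdots
\approx\Delta\psi_{0,x}\approx\Delta\psi_{\alpha_l};$$
in each case the constant $c$ cancels. Since $y\in B_0(\alpha_l,3r)$,
inequality \eqref{eq:mean} also gives
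$\langle\psi_{\alpha_l}-\psi_{\alpha_{l+1}}\rangle_y\approx
\kappa_{\alpha_l\alpha_{l+1}}$. Hence
$$\langle\psi'_a\rangle_{y_{l+1}}-\langle\psi'_a\rangle_{y_l}\approx
\langle\psi_{\alpha_{l+1}}\rangle_{y_{l+1}}
-\langle\psi_{\alpha_l}\rangle_{y_l}+\kappa_{\alpha_l\alpha_{l+1}} .$$
Sum over $l$, and use \eqref{eq:norm} at $a$ and at $b$. The sums telescope
to
$$\langle\psi'_a-\psi'_b\rangle_b\approx
\sum_{l=0}^k\kappa_{\alpha_l\alpha_{l+1}} .$$
By \eqref{eq:mean} at time $m$, the left side is $\approx\kappa'_{ab}$.
Therefore
\begin{equation}\label{eq:edge}
|\kappa'_{ab}|\leq\sum_{l=0}^k|\kappa_{\alpha_l\alpha_{l+1}}|+C_me(a).
\end{equation}

\emph{Step 4: summation.} Fix $\alpha\sim\beta$ in $V_0$. We count the
triples $(a,b,l)$ for which $(\alpha_l,\alpha_{l+1})=(\alpha,\beta)$. For
such a triple, at least one of $y_l$, $y_{l+1}$ is a center $s$ of the chain,
and $s\in S\cap B_0(\alpha,3r)$. By \eqref{eq:count} there are at most
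$CN_m$ choices for $s$. Given $s$, we have $a\in V_m\cap B_m(s,6r)$ and
$b\sim a$, which leaves at most $C$ choices for $(a,b)$. Given $s$, $a$ and
$b$, there are at most two choices for $l$, because the centers of the chain
are distinct. So the number of triples is at most $C_*N_m$, with $C_*$
independent of $m$.

Summing \eqref{eq:edge} over all pairs $a\sim b$ and using \eqref{eq:err},
we obtain
$$\sum_{a\sim b}|\kappa'_{ab}|\leq
C_*N_m\sum_{\alpha\sim\beta}|\kappa_{\alpha\beta}|+C_mZ_0 .$$
Taking the infimum over the systems at time $0$ proves the claim, and with
it Theorem \ref{thm:1}. \hfill$\Box$

\section{Proof of Theorem \ref{thm:2}}

Besides Theorem \ref{thm:1}, we use the following case of the semi-uniform
subadditive ergodic theorem.

\begin{Thm}\label{thm:semi}(\cite{Sc})
Let $G\subset TM$ be a continuous $Df$-invariant bundle along which the
Lyapunov exponents of all invariant measures are non-positive. Then for
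every $\varepsilon>0$ there is $A>0$ such that
$\|Df^n|_{G(x)}\|\leq Ae^{\varepsilon n}$ for all $x\in M$ and $n\geq0$.
\end{Thm}

{\bf Proof of Theorem \ref{thm:2}} As in Section 3, we may assume that $M$
is oriented and, after passing to an iterate, that $N=1$. Put
$$p_i=\dim(E_i\oplus\cdots\oplus E_\ell),\qquad p_{\ell+1}=0 .$$
By Lemma \ref{lem:vol} and \eqref{eq:spv},
$$\log\spr_{p_i}(f)\leq v_{p_i}(f)\leq h\quad\text{for }1\leq i\leq\ell+1 .$$
It remains to treat the degrees $k$ with $p_{i+1}<k<p_i$. If $E_i$ satisfies
(a), there are none.

Suppose that $E_i$ satisfies (b). Use a continuous metric that agrees with
the given one on each $E_j$ and makes these bundles orthogonal. Let
$\sigma_1\geq\cdots\geq\sigma_d$ be the singular values of $D_xf^n$. Those
with index in $(p_{i+1},p_i]$ are the singular values along $E_i$. If the
exponents along $E_i$ are non-positive, Theorem \ref{thm:semi} bounds these
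values above by $Ae^{\varepsilon n}$. Hence
$v_k(f)\leq v_{p_{i+1}}(f)\leq h$. If the exponents are non-negative, the
same theorem for $f^{-1}$ bounds these values below by
$A^{-1}e^{-\varepsilon n}$. Hence $v_k(f)\leq v_{p_i}(f)\leq h$. In both
cases \eqref{eq:spv} gives $\log\spr_k(f)\leq h$.

Suppose that $E_i$ satisfies (c), so that $k=p_i-1=p_{i+1}+1$. If
$E_i\oplus\cdots\oplus E_\ell$ is swept by sheets, Theorem \ref{thm:1} gives
$$\log\spr_k(f)\leq\max\{h,v_{p_{i+1}}(f)\}=h .$$
If $E_1\oplus\cdots\oplus E_i$ is swept by sheets, we apply Theorem
\ref{thm:1} to $f^{-1}$. For $f^{-1}$ this bundle is dominating and has
dimension $d-k+1$, and $E_1\oplus\cdots\oplus E_{i-1}$ is dominating and has
dimension $d-k-1$. By Poincar\'e duality,
$$\log\spr_k(f)=\log\spr_{d-k}(f^{-1})\leq\htop(f^{-1})=h .$$
This proves $\log\spr(f)\leq\htop(f)$.
\smallskip

We now prove the last two assertions, for the original $f$ and $M$. Using
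$f^{-1}$ if necessary, it suffices to consider the dominating bundle $F$ of
a splitting $E\oplus F$.

For deformations we follow the argument given by Potrie
\cite[Section 4.2]{Po} for transverse foliations. A dominated splitting with
given dimensions is unique, persists under $C^1$ perturbations, and depends
continuously on the diffeomorphism \cite[Appendix B]{BDV}. So for $g$ close
to $f$, the cone fields of the two maps satisfy
$$\cC_1(f)\subset\cC_2(g),\qquad\cC_1(g)\subset\cC_2(f).$$
If the dominating bundle of one of the two maps is swept by sheets, Lemma
\ref{lem:narrow} provides a sheet through every point tangent to its cone
field $\cC_1$. These are sheets for the other map as well. The property is
thus locally constant, hence constant on connected components.

Finally, suppose that every point is chain recurrent and that there is one
$F$-sheet. Every point is chain recurrent for each iterate of $f$ as well,
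so we may take $N=1$. Since $M$ is connected, $f$ is chain transitive.
Iterating the given sheet shows that $A_1\neq\emptyset$. By
\eqref{eq:trap}, every pseudo-orbit that starts in $A_1$ and has jumps
smaller than $\rho_{1/2}$ remains in $A_1$. Hence $A_1=M$, and $F$ is swept
by sheets. \hfill$\Box$

\end{document}
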